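# Quenched Poisson laws for random maps without decay of correlations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Haydn, Rousseau and Yang proved quenched exponential laws for hitting and return times to balls, assuming fast quenched and annealed decay of correlations. We show that for hyperbolic random systems both assumptions can be replaced by ergodicity, and we identify the limit of the whole process of visits. The uniform comparability of the sample measures is replaced by finiteness of the mutual information between noise and position. We show that this integrability condition is optimal. The results apply to nonuniformly hyperbolic random diffeomorphisms and nonuniformly expanding random maps, under arbitrary ergodic driving.

## 1. Introduction

### 1.1 Setting

Let $M$ be a closed Riemannian manifold of dimension $d$. Let $\theta$ be an invertible ergodic transformation of a standard probability space $(\Omega,\nu)$. Let $T_\omega:M\to M$ be a jointly Borel family of maps. No continuity is assumed, so maps of an interval or a domain are included by embedding. Write
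$$T^n_\omega=T_{\theta^{n-1}\omega}\circ\dots\circ T_\omega,\qquad S(\omega,x)=(\theta\omega,T_\omega x).$$

Let $d\mathbb P=d\mu^\omega\,d\nu(\omega)$ be an $S$-invariant probability measure, so that $(T_\omega)_*\mu^\omega=\mu^{\theta\omega}$. Put $\mu=\int\mu^\omega d\nu$. For an open ball $B=B(x,r)$, let $\tau^\omega_B(y)=\inf\{j\ge1:T^j_\omega y\in B\}$ and $\mu^\omega_B=\mu^\omega(\,\cdot\mid B)$. The *quenched exponential laws* state that, for $\mathbb P$-a.e. $(\omega,x)$ and all $t>0$,
$$\mu^\omega\Big(\tau_B^\omega>\frac t{\mu(B)}\Big)\to e^{-t},\qquad \mu^\omega_B\Big(\tau_B^\omega>\frac t{\mu(B)}\Big)\to e^{-t}\qquad(r\to0).\tag{1.1}$$

### 1.2 Previous results

Following work of Rousseau, Saussol and Varandas on subshifts [RSV], Haydn, Rousseau and Yang [HRY, Theorems 2.1 and 2.2] proved (1.1) under these assumptions:

- (I), (II): annealed and uniform quenched decay of correlations at a superpolynomial rate;
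- (III), (IV): distortion bounds and uniform superpolynomial contraction;
- (V): dimension bounds, and $K^{-1}\le\mu^\omega(B)/\mu(B)\le K$;
- (VI): a uniform annulus condition.

They also allow sufficiently fast polynomial rates. This covers i.i.d. compositions of two Pomeau–Manneville maps with parameters below $1/3$.

Quenched Poisson or compound Poisson laws were later proved for subshifts [CS], under a spectral gap [AFGV], and under fast polynomial mixing along sparse sequences of radii [AHV]. Wang [W] treats particular targets for intermittent maps.

The strongest general result for balls that I know is due to Auer [Au]. It gives Poisson laws for hitting and return times under ergodic driving. It assumes quenched stretched exponential mixing of all orders, uniformly smooth maps, uniformly bounded densities, and aperiodicity.

For a single map, rates of mixing have been avoided for interval maps [BSTV, BT], for Gibbs–Markov systems [Z], and for billiard-type systems with a good first return map [BS2]. Results for nonuniformly hyperbolic SRB measures assume a Young tower with tail estimates or a similar quantitative structure [CC, PS, BS1].

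### 1.3 New results

We replace (V) and (VI) by two weaker conditions.

**(H)** *Finite mutual information.* $\mathbb P=h\cdot(\nu\otimes\mu)$, where $\int h\log^+h\;d(\nu\otimes\mu)<\infty$.

**(A)** *Thin annuli.* For $\mu$-a.e. $x$ there is an integer $b\ge2$ such that $\mu(B(x,r+r^b))/\mu(B(x,r-r^b))\to1$ as $r\to0$.

A random orbit can return exactly to its starting point without being periodic, and we allow this. Put
$$\kappa(\omega,x)=\#\{n\ge1:T^n_\omega x=x\},\qquad \pi_k(x)=\int h(\omega,x)\mathbf 1_{\{\kappa(\omega,x)=k\}}\,d\nu(\omega),$$
$$\Psi_x(s)=(1-e^{-s})\sum_{k\ge0}\pi_k(x)e^{-ks},\qquad \mathcal N_r(y)=\sum_{j\ge1}\mathbf 1_B(T^j_\omega y)\,\delta_{j\mu(B)} .$$
The system is *aperiodic* if $\kappa=0$ $\mathbb P$-a.e.

**Definition.** The system has *property (Q)* if $\kappa<\infty$ $\mathbb P$-a.e. and, as $r\to0$,
$$\int e^{-\mathcal N_r(f)}d\mu^\omega\to \exp\Big(-\int_0^\infty\Psi_x(f(t))\,dt\Big)\quad\text{for }\nu\otimes\mu\text{-a.e. }(\omega,x),\tag{1.2}$$
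$$\int e^{-\mathcal N_r(f)}d\mu^\omega_B\to \exp\Big(-\kappa(\omega,x)f(0)-\int_0^\infty\Psi_x(f(t))\,dt\Big)\quad\text{for }\mathbb P\text{-a.e. }(\omega,x).\tag{1.3}$$
Both limits are required simultaneously for all continuous, compactly supported $f\ge0$ on $[0,\infty)$.

For an aperiodic system, (Q) says that $\mathcal N_r$ converges to the standard Poisson process under both $\mu^\omega$ and $\mu^\omega_B$. This implies (1.1).

In general $\pi_0\ge\pi_1\ge\cdots$ (see the end of §2), so $\pi_0>0$. The limit in (1.2) is then compound Poisson, with clusters of size $k$ arriving at rate $\pi_{k-1}(x)-\pi_k(x)$. The two limits in (1.1) become $e^{-\pi_0(x)t}$ and $\mathbf 1_{\{\kappa(\omega,x)=0\}}e^{-\pi_0(x)t}$.

The main theorem uses a qualitative form of hyperbolicity. Let $Z$ be the space of two-sided orbits $z=(\omega,(x_n)_{n\in\mathbb Z})$, and write $X_n(z)=x_n$. The map $S$ and the measure $\mathbb P$ lift to this natural extension, and we keep the same letters. Let $\mathbb P^\omega$ be the conditional measure on the fibre of $Z$ over $\omega$.

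Let $\xi$ (unstable pieces) and $\eta$ (stable pieces) be measurable partitions of $Z$, each atom of which lies in a single fibre. We identify a partition with its quotient map. Let $m_z$ be the conditional measure of $\mathbb P$ on $\xi(z)$. The following conditions are required off a null set.

- **(P1)** $S\eta(z)\subset\eta(Sz)$.
- **(P2)** There are $\chi>0$ and a finite measurable function $C$ such that $\operatorname{dist}(X_n(z),X_n(z'))\le C(z)e^{-\chi|n|}$, both for $z'\in\eta(z)$, $n\ge0$, and for $z'\in\xi(z)$, $n\le0$.
- **(P3)** For a.e. $\omega$ there is a finite measure $\sigma^\omega$ with $\eta_*m_z\ll\sigma^\omega$ for $\mathbb P^\omega$-a.e. $z$.
- **(P4)** For a.e. $z$ there are $u,K>0$ with $m_z\big(X_0\in B(X_0(z),s)\big)\le Ks^u$ for all $s>0$.
- **(P5)** There is a function $\ell=\ell(\omega,x)\ge1$ with $\log\ell\in L^1(\mathbb P)$ such that $T_\omega$ is $\ell$-bi-Lipschitz on $B(x,1/\ell)$.

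Condition (P3) expresses absolute continuity of the stable holonomy. Nothing is assumed about the tail of $C$.

**Theorem 1.** *If $\mathbb P$ is ergodic and (H), (A) and (P1)–(P5) hold, then (Q) holds.*

In the two standard smooth settings, (A) and (P1)–(P5) are automatic.

**Corollary A.** *Let the $T_\omega$ be $C^2$ diffeomorphisms with $\log^+\|T_\omega^{\pm1}\|_{C^2}\in L^1(\nu)$. Let $\mathbb P$ be an ergodic SRB measure whose Lyapunov exponents are nonzero and of both signs. Then (H) implies (Q). In particular, (Q) holds for every ergodic volume-preserving system of this kind.*

Taking $\Omega$ to be a point shows that *every ergodic hyperbolic SRB measure of a $C^2$ diffeomorphism satisfies the Poisson law at almost every centre*. To my knowledge even this case is new.

**Corollary B.** *Let $\mathbb P$ be ergodic, with $\mu^\omega\ll\mathrm{Leb}$. Suppose that (P5) holds, and that on the ball $B(x,1/\ell)$ the map $T_\omega$ is $C^1$ and the functions $\log\|(DT_\omega)^{-1}\|$ and $\log|\det DT_\omega|$ are $\alpha$-Hölder with constant $\ell$, for a fixed $\alpha>0$. Suppose also that $\int\log\|(D_xT_\omega)^{-1}\|\,d\mathbb P<0$. Then (H) implies (Q).*

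Critical points and discontinuities are allowed. For example, we obtain the Poisson law for Pomeau–Manneville maps with parameters in $(0,a_*]$, for any $a_*<1$ and any ergodic driving (§4.3).

When fast mixing is available, no assumption on unstable leaves is needed. Suppose that for each $\omega$ the manifold is partitioned into "local stable leaves". These are the level sets of a jointly Borel map, and they may be single points.

**Theorem 2.** *Assume (H) and (A), and that $\mu$ has positive lower pointwise dimension almost everywhere. Suppose that for a.e. $\omega$ every leaf $\gamma$ satisfies $\operatorname{diam}T^n_\omega\gamma\le\delta(n)$, and that*
$$\Big|\int\phi\cdot\psi\circ T^n_\omega\,d\mu^\omega-\mu^\omega(\phi)\,\mu^{\theta^n\omega}(\psi)\Big|\le\lambda_\omega(n)\|\phi\|_{\rm Lip}\|\psi\|_\infty\tag{1.4}$$
*whenever $\psi$ is constant on the leaves of $\theta^n\omega$. If $\delta$ and each $\lambda_\omega$ decay superpolynomially, with no uniformity in $\omega$ for the latter, then (Q) holds.*

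Theorem 2 contains Theorems 2.1 and 2.2 of [HRY]; see §5. Our last result shows that (H) cannot be replaced by a weaker integrability condition.

**Theorem 3.** *Let $\varphi\ge0$ be nondecreasing, with $\varphi(s)=o(s\log s)$ as $s\to\infty$. There is an aperiodic system, drawn from a compact family of analytic local diffeomorphisms of the circle, such that:*

1. *all hypotheses of Corollary B other than (H) hold;*
2. *$\mathbb P=h\cdot(\nu\otimes\mu)$ with $\int\varphi(h)\,d(\nu\otimes\mu)<\infty$;*
3. *the hitting law in (1.1) fails for every $x$, for a.e. $\omega$.*

These results concern typical centres and give no speed of convergence. Like (V), condition (H) excludes sample measures that are singular with respect to $\mu$. Theorem 1 requires hyperbolicity, which [Au] does not.

**Conventions.** Measures are completed, so projections of Borel sets and suprema over Borel parameters are measurable. For probability measures, $\|\sigma-\sigma'\|=\sup_E|\sigma(E)-\sigma'(E)|$.

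We use three consequences of the Besicovitch covering theorem [Fe, §§2.8–2.9], valid for every Borel probability measure $\sigma$ on $M$:

- The Lebesgue differentiation theorem holds.
- The maximal operator over radii $r<r_0(M)$ has weak type $(1,1)$, and hence $\int F^*d\sigma\le c_M(1+\int F\log^+F\,d\sigma)$ for $F\ge0$.
- For $\sigma$-a.e. $x$ we have $\sigma(B(x,r))\ge r^{d+1}$ for all small $r$.

## 2. A local criterion

Assume (H) throughout this section. Write
$$p=\mu(B(x,r)),\qquad h_r(\omega,x)=\mu^\omega(B(x,r))/p,\qquad h^*=\sup_{r<r_0}h_r .$$
By differentiation, $h_r\to h$ almost everywhere for $\nu\otimes\mu$. By the maximal inequality, $h^*\in L^1(\nu\otimes\mu)$. Also $\int h(\omega,x)\,d\nu(\omega)=1$ for $\mu$-a.e. $x$.

The next lemma is a form of Maker's theorem [Ma].

**Lemma 4.** *Suppose $0\le F_r\le3h^*$ and $F_r\to0$ $\nu\otimes\mu$-a.e. Then, $\nu\otimes\mu$-a.e.,*
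$$\frac1N\sum_{j=1}^NF_r(\theta^j\omega,x)\to0$$
*as $r\to0$ and $N\to\infty$ independently.*

*Proof.* Fix a typical $x$. By Birkhoff's theorem, the upper limit is at most $\int\sup_{r<1/i}F_r(\cdot,x)\,d\nu$ for every $i$. This tends to $0$ by dominated convergence. ∎

Taking $F_r=|h_r-h|$ and applying Birkhoff's theorem to $h(\cdot,x)$ gives
$$\sum_{j=1}^N\mu^{\theta^j\omega}(B(x,r))=(1+o(1))\,N\mu(B(x,r))\qquad(r\to0,\ N\to\infty).\tag{2.1}$$

If (A) holds, put $A_r=B(x,r+r^b)\setminus B(x,r-r^b)$. Use (2.1) and the convergence $h_s\to h$ at the radii $s=r\pm r^b$. Since $0<h<\infty$ $\mathbb P$-a.e., we get for $\mathbb P$-a.e. $(\omega,x)$ and every $L$
$$\sum_{j=1}^{\lceil L/p\rceil}\mu^{\theta^j\omega}(A_r)\to0,\qquad \frac{\mu^\omega(A_r)}{\mu^\omega(B)}\to0.\tag{2.2}$$
If two points are less than $r^b$ apart and exactly one of them lies in $B$, then both lie in $A_r$.

**Proposition 5.** *Suppose that for $\mathbb P$-a.e. $(\omega,x)$ there are integers $g=g(r)\to\infty$ with $gp\to0$ such that:*

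- **(L1)** $\mu^\omega_B\big\{y:\sum_{j=1}^g\mathbf 1_B(T^j_\omega y)=\kappa(\omega,x)\big\}\to1$;
- **(L2)** *for every $L\in\mathbb N$, the vector $V=(\mathbf 1_B\circ T^j_\omega)_{g<j\le\lceil L/p\rceil}$ satisfies $\|V_*\mu^\omega_B-V_*\mu^\omega\|\to0$.*

*Then (Q) holds.*

*Proof.* We use a Laplace-transform version of the telescoping argument of [HSV, RSV, CS]. Lemma 4 takes the place of quantitative error estimates.

By (L1), $\kappa<\infty$ $\mathbb P$-a.e. Redefine $\kappa$ to be $0$ where it is infinite. Let $\mathfrak F_L$ be the set of $L$-Lipschitz functions $f:[0,\infty)\to[0,L]$ that vanish on $[L,\infty)$. By monotone approximation it suffices to treat $f\in\mathfrak F_L$ for each $L$. Put
$$\Phi^\omega_f(y)=\exp\Big(-\sum_{j\ge1}f(jp)\mathbf 1_B(T^j_\omega y)\Big),$$
$$\epsilon_r(\omega,x)=\sup_{f\in\mathfrak F_L}\big|\mu^\omega_B(\Phi^\omega_f)-e^{-\kappa(\omega,x)f(0)}\mu^\omega(\Phi^\omega_f)\big|,$$
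with $\epsilon_r=0$ if $\mu^\omega(B)=0$.

We first check that $\epsilon_r\to0$ $\mathbb P$-a.e. Under $\mu^\omega_B$, by (L1), the terms with $j\le g$ sum to $\kappa f(0)+O(\kappa Lgp)$ with probability tending to one. Under $\mu^\omega$, by (2.1), they vanish with probability tending to one. The remaining terms depend only on $V$, so (L2) gives the claim.

Where $h=0$ we have $h_r\to0$. Hence Lemma 4 applies to $F_r=h_r\epsilon_r+|h_r-h|$.

Fix a $\nu\otimes\mu$-typical $(\omega,x)$ and $f\in\mathfrak F_L$. Let
$$N=\lceil L/p\rceil,\qquad f_j=f(\cdot+jp)\in\mathfrak F_L,\qquad w_j=\mu^{\theta^j\omega}\big(\Phi^{\theta^j\omega}_{f_j}\big).$$
Then $w_N=1$, and $w_0$ is the left side of (1.2). Equivariance gives
$$w_{j-1}=w_j-(1-e^{-f(jp)})\,\mu^{\theta^j\omega}\big(\mathbf 1_B\Phi^{\theta^j\omega}_{f_j}\big)=(1-a_j)w_j+e_j,$$
where
$$a_j=p\,h(\theta^j\omega,x)\,(1-e^{-f(jp)})\,e^{-\kappa(\theta^j\omega,x)f(jp)},\qquad |e_j|\le pF_r(\theta^j\omega,x).$$
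By Lemma 4, $\sum_{j\le N}|e_j|\to0$. Since $h(\theta^j\omega,x)=o(j)$, we also have $\max_{j\le N}a_j\to0$.

Apply Birkhoff's theorem to each function $h\mathbf 1_{\{\kappa=k\}}$, and approximate $(1-e^{-f})e^{-kf}$ by step functions. The terms $a_j$ with $\kappa(\theta^j\omega,x)=k$ then have limiting sum $\pi_k(x)\int(1-e^{-f})e^{-kf}dt$. Those with $\kappa>k_0$ contribute at most $L\sum_{k>k_0}\pi_k(x)$ in the limit. Hence $\sum_ja_j\to\int\Psi_x(f(t))\,dt$.

Therefore $w_0=\prod_j(1-a_j)+o(1)$ has the limit stated in (1.2). Finally, (1.3) follows from (1.2) and $\epsilon_r\to0$. ∎

We verify (L1) by a density argument, as in [Sa].

**Lemma 6.** *Fix a function $g(r)\to\infty$. Let $Y$ be the set of $(\omega,y)$ with $\kappa(\omega,y)<\infty$ and the following property: for all small $r$ and all $1\le j\le g(r)$, either $T^j_\omega y=y$ or $\operatorname{dist}(T^j_\omega y,y)\ge2r$. Then (L1) holds at $\mathbb P$-a.e. point of $Y$.*

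*Proof.* Let $Y_{k,i}$ be the subset of $Y$ where $\kappa=k$ and where, for all $r<1/i$, the alternative holds and all exact returns occur by time $g(r)$. These sets exhaust $Y$.

If $(\omega,y)\in Y_{k,i}$, $y\in B(x,r)$ and $r<1/i$, then the orbit of $y$ visits $B(x,r)$ exactly $k$ times during $[1,g]$. So (L1) holds at each point of the $\omega$-section of $Y_{k,i}$ that is a $\mu^\omega$-density point of that section. ∎

**Monotonicity of $\pi_k$.** Send $z\in Z$ with $\kappa=k+1$ to $S^nz$, where $n\ge1$ is least with $X_n=X_0$. This map is injective and piecewise a power of $S$. It leaves $X_0$ unchanged and takes values in $\{\kappa=k\}$. Since $\pi_k(x)=\mathbb P(\kappa=k\mid X_0=x)$, it follows that $\pi_{k+1}\le\pi_k$ $\mu$-a.e.

## 3. Proof of Theorem 1

After a suitable time of order $|\log r|$, the measure $\mu^\omega_B$ is mostly a mixture of the measures $m_z$. From then on, loss of memory without a rate is enough. Pushing a small target forward to macroscopic size is also the strategy of [Z].

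### 3.1 Loss of memory up to a finite extension

The following lemma is a fibred analogue of Berbee's dichotomy for absolute regularity [Be]; compare also [Le].

**Lemma 7.** *Let $\mathbb P$ be ergodic and assume (P1)–(P3). There are an integer $q\ge1$ and a factor map $\zeta:(Z,\mathbb P,S)\to(\Omega',\nu',\theta')$, with $\theta'$ invertible, such that modulo null sets:*

1. *$\omega$ is a function of $\zeta$, and given $\omega$ the variable $\zeta$ is uniform on $q$ points;*
2. *$\zeta$ is a function of $\xi$, and also a function of $\eta$;*
3. *$\|(\eta\circ S^n)_*m_z-(\eta\circ S^n)_*\mathbb P^{\zeta(z)}\|\to0$, where $\mathbb P^{\zeta(z)}$ is the conditional measure given $\zeta$.*

*Proof.* Since $\eta_*\mathbb P^\omega$ is the average of the measures $\eta_*m_z$, it has a density with respect to $\sigma^\omega$. The zero set of this density is null for almost every $\eta_*m_z$. Thus (P3) gives
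$$\eta_*m_z\ll\eta_*\mathbb P^\omega\quad\text{for a.e. }z.\tag{3.1}$$

By (P1), the completed $\sigma$-algebras $\mathcal F_n=\sigma(\eta\circ S^n)$ decrease. Their intersection $\mathcal F_\infty$ is $S$-invariant and contains $\sigma(\omega)$. Let $\zeta$ be the corresponding factor. The function $z\mapsto\mathbb P^\omega(\zeta=\zeta(z))$ is invariant, so it equals a constant $a\ge0$. Since $\zeta$ is a function of $\eta$, (3.1) gives
$$\beta:=\int\|\zeta_*m_z-\zeta_*\mathbb P^\omega\|\,d\mathbb P(z)<1 .$$

Next, $\mathbb E[\phi\mid\xi\circ S^n]\to\phi$ in $L^1$ for every $\phi\in L^1(\mathbb P)$. Indeed, it suffices to consider a bounded function of $\omega$ times a Lipschitz function of finitely many $X_j$. By (P2), its oscillation on the atom of $\xi\circ S^n$ through $z$ is $O(C(S^nz)e^{-\chi n})$, which tends to $0$ in probability.

Let $\mathcal A\subset\mathcal F_\infty$ be a finite partition. Each $S^n\mathcal A$ is again such a partition, so invariance of $\mathbb P$ gives
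$$\beta\ge\int\sum_{E\in\mathcal A}\big(\mathbb P(E\mid\xi\circ S^n)-\mathbb P^\omega(E)\big)^+d\mathbb P\ \xrightarrow[n\to\infty]{}\ \int\big(1-\mathbb P^\omega(\mathcal A(z))\big)\,d\mathbb P(z).$$
Letting $\mathcal A$ increase to $\mathcal F_\infty$ yields $\beta\ge1-a$. Hence $a>0$, and $\zeta_*\mathbb P^\omega$ is uniform on $q=1/a$ points. This proves (1).

A probability measure on $q$ points is at distance at most $1-1/q$ from the uniform measure, with equality only for a point mass. Since $\beta\ge1-1/q$, almost every $\zeta_*m_z$ is a point mass. This proves (2).

By (2) and (3.1), the restriction of $m_z$ to $\sigma(\eta)$ has a density $\phi_z$ with respect to $\mathbb P^{\zeta(z)}$. The distance in (3) equals
$$\tfrac12\big\|\mathbb E^{\zeta(z)}[\phi_z\mid\eta\circ S^n]-1\big\|_{L^1(\mathbb P^{\zeta(z)})}.$$

For $E$ in a countable generating algebra, reverse martingale convergence gives $\mathbb P(E\mid\mathcal F_n)\to\mathbb P(E\mid\zeta)$ a.e. Since $\zeta$ is $\mathcal F_n$-measurable, $\mathbb P(E\mid\mathcal F_n)$ is also the conditional probability of $E$ given $\eta\circ S^n$ under almost every $\mathbb P^\zeta$. By density of simple functions, for a.e. value of $\zeta$ we get
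$$\mathbb E^\zeta[\phi\mid\eta\circ S^n]\to\mathbb E^\zeta\phi\quad\text{in }L^1(\mathbb P^\zeta)$$
simultaneously for all $\phi\in L^1(\mathbb P^\zeta)$. Taking $\phi=\phi_z$ proves (3). ∎

**Reduction to $q=1$.** Regard the same maps as a system driven by $(\Omega',\nu',\theta')$, which is ergodic. Its sample measure $\mu^{\omega'}$ is the law of $X_0$ given $\zeta=\omega'$. Thus $\mu^\omega$ is the average of the $q$ measures $\mu^{\omega'}$ with $\omega'$ over $\omega$.

The marginal $\mu$ and the functions $\pi_k$ are unchanged. The new density satisfies $h'\le qh$. The orbit space is still $Z$, and by Lemma 7(2) the atoms of $\xi$ and $\eta$ lie in the new fibres. So all hypotheses persist.

Property (Q) over $\Omega'$ implies (Q) over $\Omega$. For (1.2), average over the $q$ lifts. For (1.3), note that $\mu^\omega_B$ is a convex combination of the measures $\mu^{\omega'}_B$ with weights $h'_r(\omega',x)/(qh_r(\omega,x))$. For $\mathbb P$-a.e. $(\omega,x)$, the lifts with $h'(\omega',x)>0$ satisfy (1.3), and the weights of the other lifts tend to $0$.

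We may therefore assume that
$$D_n(z):=\|(\eta\circ S^n)_*m_z-(\eta\circ S^n)_*\mathbb P^\omega\|\to0\quad\text{a.e.}\tag{3.2}$$

### 3.2 Slow recurrence

**Lemma 8.** *For $\mu$-a.e. $x$ there is $u>0$ with $\mu(B(x,r))=O(r^u)$. For a.e. $z$ and every $\varepsilon>0$, we have $\operatorname{dist}(X_n,X_0)\ge e^{-\varepsilon n}$ for all large $n$.*

*Proof.* Let $G_{u,K}$ be the set where $C\le K$ and (P4) holds with the constants $u,K$. Countably many of these sets cover almost all of $Z$.

Integrating over the atoms of $\xi$ shows that $\mu'=(X_0)_*(\mathbb P|_{G_{u,K}})$ satisfies $\mu'(B(x,r))\le K(2r)^u$ for all $x$ and $r$. For $\mu$-a.e. $x$, one of the derivatives $d\mu'/d\mu$ is positive at $x$. The first claim follows by differentiation.

Now fix $G=G_{u,K}$ of positive measure, a number $0<\varepsilon<\chi/2$, and a small $\gamma>0$. For typical $z$, let $k$ be the last time up to $n$ with $S^kz\in G$. By Birkhoff's theorem, $k/n\to1$ and $\sum_{j=k}^{n-1}\log\ell(S^jz)=o(n)$. By invariance and the Borel–Cantelli lemma, it therefore suffices to prove that $\sum_n\sum_{n/2\le k\le n}\mathbb P(F_{n,k})<\infty$, where
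$$F_{n,k}=\Big\{z\in G:\ \prod_{j=0}^{n-k-1}\ell(S^jz)\le e^{\gamma n},\quad \operatorname{dist}(X_{n-k},X_{-k})<e^{-\varepsilon n}\Big\}.$$

Let $z,z'\in F_{n,k}$ lie in the same atom of $\xi$, and put $d_j=\operatorname{dist}(X_j(z),X_j(z'))$. By (P2),
$$d_{n-k}\le2e^{-\varepsilon n}+Ke^{-\chi k}\le(K+2)e^{-\varepsilon n}.$$
Suppose that $d_0<e^{-\gamma n}$. By induction, the upper Lipschitz bound in (P5) gives $d_j<1/\ell(S^jz)$ for $0\le j<n-k$. The lower Lipschitz bound then gives $d_0\le(K+2)e^{(\gamma-\varepsilon)n}$.

Cover $M$ by $O(e^{\gamma dn})$ sets of diameter less than $e^{-\gamma n}$. In each of them, the image of $F_{n,k}\cap\xi(z)$ under $X_0$ has diameter $O(e^{(\gamma-\varepsilon)n})$. So (P4) gives
$$m_z(F_{n,k})=O\big(e^{\gamma dn}e^{(\gamma-\varepsilon)un}\big)$$
uniformly in $z$ and $k$. This is exponentially small if $\gamma$ is small enough. ∎

### 3.3 Verification of the criterion

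Fix a $\mathbb P$-typical $(\omega,x)$, take $b$ from (A), and put
$$n=\lceil(b+1)|\log r|/\chi\rceil,\qquad g=3n .$$
Lemma 8 gives $gp\to0$. For small $\varepsilon$ we have $e^{-\varepsilon g}\ge2r$ for all small $r$, so Lemmas 8 and 6 give (L1). Only countably many functions $g$ occur, so the null sets can be combined.

It remains to prove (L2). Fix $L$ and a rational $\varepsilon>0$. By (3.2) we can choose $n_0$, and then $K$, so that
$$G=\{z:\ D_{n_0}(z)\le\varepsilon,\ \ C(z)\le K,\ \ \mathbb P^{\omega(z)}(C\circ S^{n_0}>K)\le\varepsilon\}$$
has measure greater than $1-\varepsilon$. We work in the fibre over $\omega$. Put $E=\{X_0\in B\}$ and $V=(\mathbf 1_B(X_j))_{g<j\le\lceil L/p\rceil}$.

*Step 1: choosing a time.* Let $Y_i$ be the set of $z$ such that, for every $n'\ge i$, fewer than $\varepsilon n'$ of the times $k\in[n',2n')$ have $S^kz\notin G$. By Birkhoff's theorem, the sets $Y_i$ increase to a set of full measure.

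By differentiation, $\mathbb P^\omega(Y_i\mid E)\to\mathbb P(Y_i\mid\omega,X_0=x)$ as $r\to0$. This limit tends to $1$ as $i\to\infty$. Hence $\mathbb P^\omega(Y_n\mid E)\to1$. Averaging over $k$, we find for each small $r$ a time $k\in[n,2n)$ with
$$\mathbb P^\omega(S^{-k}G\mid E)\ge1-2\varepsilon .$$

*Step 2: filling the ball with atoms.* Let $E'$ be the union of the atoms of $\xi\circ S^k$ through those $z\in S^{-k}G$ for which $X_0(z)\in B(x,r-r^b)$. For small $r$ we have $Ke^{-\chi k}<r^b$, so (P2) gives $E'\subset E$. By Step 1 and (2.2),
$$\|\mathbb P^\omega(\cdot\mid E)-\mathbb P^\omega(\cdot\mid E')\|=\mathbb P^\omega(E\setminus E'\mid E)\le2\varepsilon+o(1).\tag{3.3}$$

*Step 3: coupling.* Take one of these atoms. Let $w$ be distributed according to its conditional measure, and let $w'$ be distributed according to $\mathbb P^\omega$. By the definition of $G$, they can be coupled so that, with probability at least $1-2\varepsilon$,
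$$\eta(S^{k+n_0}w)=\eta(S^{k+n_0}w')\quad\text{and}\quad C(S^{k+n_0}w')\le K .$$
On this event, (P2) gives, for small $r$ and all $j>g$,
$$\operatorname{dist}(X_j(w),X_j(w'))\le Ke^{-\chi(n-n_0)}<r^b .$$
So $V(w)=V(w')$ unless $X_j(w')\in A_r$ for some $g<j\le\lceil L/p\rceil$. By (2.2) this exception has probability $o(1)$, and the bound does not depend on the atom.

Averaging over the atoms of $E'$ and using (3.3), we obtain
$$\|V_*\mu^\omega_B-V_*\mu^\omega\|\le4\varepsilon+o(1).$$
Since $g$ does not depend on $\varepsilon$, (L2) follows. Proposition 5 now proves Theorem 1. ∎

## 4. Smooth systems

### 4.1 Proof of Corollary A

Here $Z=\Omega\times M$. We use two standard facts of random Pesin theory. See [LQ, Chapters III, IV and VI] for independent compositions, and [BL, KL] for general driving.

**(F1)** There are measurable partitions $\xi$ and $\eta$ satisfying (P1) and (P2) that are subordinate to the unstable and stable manifolds. That is, for a.e. $z$, the atom of $z$ is a relatively compact neighbourhood of $z$ in the corresponding leaf.

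**(F2)** For a.e. $\omega$, countably many Borel sets $R$ (small pieces of Pesin blocks) cover $\mu^\omega$-almost all of $M$, and each has the following properties.

- It lies in a chart that is a product of two Euclidean balls.
- Through each $y\in R$ pass open discs $D^u(y)$ and $D^s(y)$ of its unstable and stable manifolds. They are graphs over the first and second factor respectively, with uniformly bounded $C^{1,1}$ norms.
- Discs of the same type are equal or disjoint. Discs of opposite types meet transversally in exactly one point.
- The holonomy along the stable discs between any two unstable discs is absolutely continuous.

The SRB property says that $m_z$ is absolutely continuous with respect to leaf volume. Equivalently, the conditional measures of each $\mu^\omega|_R$ on the unstable discs are absolutely continuous.

Condition (P5) holds with $\ell=\max(\operatorname{Lip}T_\omega,\operatorname{Lip}T_\omega^{-1})$. Condition (P4) follows from the SRB property by differentiation.

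*Verification of (P3).* For a.e. $y\in R$ there is $i$ with $\eta(\omega,y)\supset D^s(y)\cap B(y,1/i)$. Subdivide $R$ according to $i$, and then into sets of diameter less than $1/i$. We may thus assume that points of $R$ on the same stable disc lie in the same atom of $\eta$.

Fix an unstable disc $D$ of $R$, and let $\mathrm{pr}(y)$ be the point $D^s(y)\cap D$. Then $\eta=\Gamma\circ\mathrm{pr}$ on $R$ for a measurable map $\Gamma$. The measure $m_z|_R$ is carried by countably many unstable discs, since these are disjoint open subsets of one leaf. On each of them $\mathrm{pr}$ is a holonomy. Hence
$$\eta_*(m_z|_R)\ll\Gamma_*\big(\mathrm{Leb}_D|_{\mathrm{pr}(R)}\big).$$
The right side does not depend on $z$. A weighted sum of these measures over all $R$ serves as $\sigma^\omega$.

*Verification of (A).* Put $b=2d+4$, and let $x\in R$. Parametrize an unstable disc $D$ as a graph $v\mapsto\psi(v)$, and put $F(v)=\operatorname{dist}(x,\psi(v))^2$.

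On the convex hull of $\psi^{-1}B(x,2r)$ we have $\operatorname{dist}(x,\psi(v))=O(r)$. At such distances, $\operatorname{dist}(x,\cdot)^2$ has uniformly positive Hessian and gradient $O(r)$. Since $D\psi$ is uniformly Lipschitz, $F$ is uniformly strongly convex on this hull for small $r$.

The condition $\psi(v)\in A_r$ confines $F(v)$ to an interval of length $4r^{b+1}$. On each line it therefore defines a set of length $O(r^{b/2})$. By Fubini's theorem, $\mathrm{Leb}_D(A_r)=O(r^{d+2})$, uniformly in $D$.

Let $R_K\subset R$ be the set where the conditional density on the unstable discs is at most $K$. Then $\mu^\omega(R_K\cap A_r)=O(r^{d+2})$. Almost every $x$ is a density point of some $R_K$ and satisfies $\mu^\omega(B(x,r))\ge r^{d+1}$ for small $r$. For such $x$,
$$\mu^\omega(A_r)=o\big(\mu^\omega(B(x,r+r^b))\big).$$
Since $h_s(\omega,x)\to h(\omega,x)\in(0,\infty)$, the same relation holds for $\mu$. This is (A), so Theorem 1 applies.

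Finally, an invariant volume is SRB and has $h=1$. For a single map we have $h=1$ and $\kappa\in\{0,\infty\}$, so (Q) forces $\kappa=0$ a.e. ∎

### 4.2 Proof of Corollary B

Write $\mu^\omega=\rho_\omega\mathrm{Leb}$. Since $\mu\ll\mathrm{Leb}$, condition (A) holds with $b=2$ by differentiation. Let $\eta$ be the partition according to the value of $(\omega,X_0)$. Then (P1) and the stable half of (P2) are trivial.

We construct $\xi$ satisfying (P2) and $(X_0)_*m_z\ll\mathrm{Leb}$. The latter property gives both (P3) and (P4).

*Inverse branches.* Choose $\chi>0$ with $\int\log\|(DT)^{-1}\|\,d\mathbb P<-3\chi$. For typical $z$, let $\ell_n$ and $v_n$ be the values of $\ell$ and $\log\|(DT)^{-1}\|$ at $S^{-n}z$. Then $\ell_n=e^{o(n)}$, and $\sum_{j=1}^nv_j\le c-3\chi n$ for some $c=c(z)\ge0$.

By (P5), the map $T_{\theta^{-n}\omega}$ has an $\ell_n$-Lipschitz $C^1$ inverse branch
$$\iota_n:B(X_{-n+1},\ell_n^{-2})\to B(X_{-n},\ell_n^{-1})$$
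sending $X_{-n+1}$ to $X_{-n}$. Choose $\delta=\delta(z)>0$ so small that the numbers $\delta_n=\delta e^{c-2\chi(n-1)}$ satisfy
$$\delta_n<\ell_n^{-2}\ \text{ for all }n\ge1,\qquad \sum_{n\ge1}\ell_n(\ell_n\delta_n)^\alpha\le\min\big(\chi,\tfrac12\log2\big).$$

By induction, $\phi^z_n=\iota_n\circ\dots\circ\iota_1$ is defined on $B(X_0,\delta)$ and satisfies
$$\|D\phi^z_n\|\le\exp\sum_{j=1}^n(v_j+\chi)\le e^{c-2\chi n}.$$
Indeed, the image of $\phi^z_{n-1}$ lies within $\delta_n$ of $X_{-n+1}$. So $\phi^z_n$ is defined, and its image lies within $\ell_n\delta_n$ of $X_{-n}$, where the Hölder bound applies. The same Hölder bounds show that the Jacobian of $\phi^z_n$ varies by a factor of at most $2$.

*The partition.* By Vitali's theorem, for each $i$ almost all of $M$ is a countable disjoint union of open balls of radius less than $1/i$. Hence almost all of $Z$ splits into countably many Borel sets $U$, each with an open ball $Q$ such that
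$$X_0(z)\in Q\subset B(X_0(z),\delta(z))\quad\text{for all }z\in U.$$

Over the same $\omega$, two branches $\phi^z_n|_Q$ and $\phi^{z'}_n|_Q$ are either equal or have disjoint images. This is because both are right inverses of the same map and have open images, so their coincidence set is open and closed in $Q$.

On $U$, let $\xi_n$ be the partition according to $(\omega,\phi^z_n|_Q)$. It is measurable, since a branch is determined by its value at the centre of $Q$. The partitions $\xi_n$ increase. Let $\xi$ be their join on each $U$. The bound on $D\phi_n^z$ gives (P2).

*Absolute continuity.* On $(U/\xi)\times Q$, consider the measures
$$\Pi=(\xi,X_0)_*(\mathbb P|_U),\qquad \Lambda=\xi_*(\mathbb P|_U)\otimes\mathrm{Leb}.$$
Let $W$ be a measurable set that depends on the first coordinate only through $\xi_n$, and suppose $\Lambda(W)\le\varepsilon^2$. The atoms over which the section of $W$ has volume greater than $\varepsilon$ have total probability at most $\varepsilon$.

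Over the other atoms, the condition $(\xi,X_0)\in W$ confines $X_{-n}$ to a set that depends only on $\omega$. By disjointness of the branches and bounded distortion, this set has volume at most $2\varepsilon\,\mathrm{Leb}(M)/\mathrm{Leb}(Q)$. Under $\mathbb P^\omega$, the point $X_{-n}$ has density $\rho_{\theta^{-n}\omega}$. Therefore
$$\Pi(W)\le\varepsilon+\mathbb P\{\rho_\omega(x)>\varepsilon^{-1/2}\}+2\varepsilon^{1/2}\,\mathrm{Leb}(M)/\mathrm{Leb}(Q).$$
This bound is independent of $n$ and tends to $0$ with $\varepsilon$. The sets $W$ form a generating algebra as $n$ varies, so $\Pi\ll\Lambda$. Thus $(X_0)_*m_z\ll\mathrm{Leb}$ a.e., and Theorem 1 applies. ∎

**Remark.** Condition (H) holds whenever $\iint\rho_\omega\log^+\rho_\omega\,d\mathrm{Leb}\,d\nu<\infty$. Indeed, $h=\rho_\omega/\bar\rho$ with $\bar\rho=\int\rho_\omega\,d\nu$, and $\bar\rho\log^+(1/\bar\rho)\le1$.

### 4.3 Two examples

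**Intermittent maps.** Let $a:\Omega\to(0,a_*]$ be measurable, with $a_*<1$. Define
$$T_\omega x=x\big(1+(2x)^{a(\omega)}\big)\ \text{ on }[0,\tfrac12),\qquad T_\omega x=2x-1\ \text{ on }[\tfrac12,1].$$
By [AHNTV], for a large constant $c$ the transfer operators $\mathcal L_\omega$ preserve the cone of continuous decreasing $\phi\ge0$ on $(0,1]$ with $x^{1+a_*}\phi$ increasing and $\phi\le cx^{-a_*}\int\phi$. Moreover, $\|\mathcal L^n_\omega(\phi-\psi)\|_1\to0$ uniformly over $\omega$ and over probability densities $\phi,\psi$ in this cone.

So $\rho_\omega=\lim_n\mathcal L^n_{\theta^{-n}\omega}1$ exists in $L^1$, is equivariant, and is at most $cx^{-a_*}$. The remark gives (H).

The span of the cone contains $C^1$. Hence $\|\mathcal L_\omega^n\phi\|_1\to0$ for every $\phi\in L^1$ of mean zero. The sections of an invariant set therefore have measure $0$ or $1$, and so $\mathbb P$ is ergodic.

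The remaining hypotheses of Corollary B hold with $\ell(x)=c'/\operatorname{dist}(x,\{0,\frac12,1\})$, since $T_\omega'>1$ away from $0$. Each $T^n_\omega$ has finitely many fixed points, so the system is aperiodic. Thus the Poisson law and (1.1) hold.

**Clustering at typical centres.** Compose, independently and with equal probabilities, the automorphisms of $\mathbb T^2$ given by $\begin{pmatrix}1&\pm2\\0&1\end{pmatrix}$ and $\begin{pmatrix}1&0\\\pm2&1\end{pmatrix}$. The generated group acts ergodically, so the skew product is ergodic. The exponents are nonzero by Furstenberg's theorem, so Corollary A applies.

For a.e. $x$, the exact returns are the returns to the identity of the simple random walk on the free group of rank two. That walk returns with probability $1/3$. So $\pi_0=2/3$, and the hitting law at almost every centre is $e^{-2t/3}$.

## 5. Proof of Theorem 2

We may assume that $\delta$ is nonincreasing. Fix a typical $\omega$. For $u,K>0$, let $Y$ be the set of $y$ such that
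$$\mu(B(y,s))\le Ks^u\ \text{ for all }s>0,\qquad h^*(\theta^n\omega,y)\le Kn\ \text{ for all }n\ge1 .$$
Since $h^*\in L^1(\nu\otimes\mu)$ and $\mathbb P\ll\nu\otimes\mu$, countably many such sets cover $\mu^\omega$-almost all of $M$. We verify the hypotheses of Proposition 5 at a.e. $x\in Y$, with
$$k=\lceil r^{-u/4}\rceil,\qquad g=2k.$$
Clearly $gp\to0$.

*Condition (L1).* Let $n$ be large, and put $s=n^{-3/u}$ and $n'=\lfloor n/2\rfloor$. Choose a maximal $s$-separated set $\{y_i\}\subset Y$. It has $O(s^{-d})$ points, and the balls $B(y_i,2s)$ have bounded overlap. If $y\in Y$ and $\operatorname{dist}(T^n_\omega y,y)<s$, then for some $i$ we have $y\in B(y_i,s)$ and $T^n_\omega y\in B(y_i,2s)$.

The union of the leaves that meet $(T^{n-n'}_{\theta^{n'}\omega})^{-1}B(y_i,2s)$ lies in $(T^{n-n'}_{\theta^{n'}\omega})^{-1}B(y_i,3s)$. So its $\mu^{\theta^{n'}\omega}$-measure is at most $K^2n(3s)^u$.

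Apply (1.4) at time $n'$. Take $\psi$ to be the indicator of this union, and $\phi$ a Lipschitz function between $\mathbf 1_{B(y_i,s)}$ and $\mathbf 1_{B(y_i,2s)}$. Summing over $i$ gives
$$\mu^\omega\{y\in Y:\operatorname{dist}(T^n_\omega y,y)<n^{-3/u}\}=O\big(n^{-2}+s^{-d-1}\lambda_\omega(n')\big).$$
This is summable in $n$. So for a.e. $y\in Y$ we have $\operatorname{dist}(T^n_\omega y,y)\ge n^{-3/u}$ for all large $n$. Since $g^{-3/u}\ge2r$ for small $r$, Lemma 6 gives (L1).

*Condition (L2).* Any event determined by $V$ has the form $(T^k_\omega)^{-1}E$, where $E$ is defined by the same condition on the orbit starting at time $k$. Let $\tilde E$ be the union of the leaves that meet $E$.

For small $r$ we have $\delta(k)<r^b$. So the orbit of a point of $\tilde E\setminus E$, started at time $k$, enters $A_r$ at some time in $(g,\lceil L/p\rceil]$. By (2.2), $\mu^{\theta^k\omega}(\tilde E\setminus E)=o(1)$, uniformly over the events.

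Choose $\phi$ with $\mathbf 1_B\le\phi\le\mathbf 1_{B(x,r+r^b)}$ and $\|\phi\|_{\rm Lip}\le2r^{-b}$. By (1.4), (2.2) and the bound $\mu^\omega(B)\ge r^{d+1}$,
$$\mu^\omega_B\big((T^k_\omega)^{-1}E\big)\le\frac{\mu^\omega(\phi)\,\mu^{\theta^k\omega}(\tilde E)+2r^{-b}\lambda_\omega(k)}{\mu^\omega(B)}\le\mu^\omega\big((T^k_\omega)^{-1}E\big)+o(1).$$
Taking the supremum over the events proves (L2). ∎

**Comparison with [HRY].** Their condition (V) gives $h\le K$ and positive dimension, and (VI) gives (A). Condition (II) gives (1.4), and the contraction of stable leaves is the one used in [HRY, §4.1]. Their Proposition 3.1 gives aperiodicity.

They do not assume that $\nu$ is ergodic. However, (I) and the mean ergodic theorem show that each Lipschitz function of $x$ has constant conditional expectation on the $S$-invariant $\sigma$-algebra. So almost every ergodic component of $\nu$ has the same marginal $\mu$, and Theorem 2 applies to each component.

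## 6. Proof of Theorem 3

Let $f$ be the Möbius diffeomorphism of $\mathbb R/\mathbb Z$ defined by $\tan\pi f(x)=e^{-1}\tan\pi x$. The measure $f^n_*\mathrm{Leb}$ has density at most $e^n$, and it gives mass at least $1/2$ to $B(0,e^{-n})$.

Put $\psi(n)=\sup_{1\le s\le e^n}\varphi(s)/s$. Since $\psi(n)=o(n)$, there is a positive integer random variable $J$ with
$$\mathbb E\,[J(1+\psi(J))]<\infty,\qquad \mathbb E\,J^2=\infty .$$

*The system.* Let $(n_j)_{j\in\mathbb Z}$ be the stationary concatenation of independent blocks $(0,1,\dots,J,\dots,1,0)$. Let $(U_j)_{j\in\mathbb Z}$ be i.i.d. uniform points of the circle, independent of $(n_j)$. The shift on $\omega=(n_j,U_j)_j$ is ergodic. Define
$$c_\omega(x)=U_0+f^{n_0}(x),\qquad T_\omega=c_{\theta\omega}\circ\Delta_\omega\circ c_\omega^{-1},\qquad \mu^\omega=(c_\omega)_*\mathrm{Leb},$$
where $\Delta_\omega$ is the doubling map if $n_0=n_1=0$ and the identity otherwise.

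Each $T_\omega$ is $f$, $f^{-1}$ or the doubling map, composed with rotations. The measures $\mu^\omega$ are equivariant, and $\mu=\mathrm{Leb}$. The system is conjugate to the skew product of the maps $\Delta_\omega$. That skew product is ergodic, because doubling occurs infinitely often.

We have $\log T_\omega'=\log\Delta_\omega'+\log h-\log h\circ S$. So the Lyapunov exponent is $\nu(n_0=n_1=0)\log2>0$.

For fixed $x$ and $n\ge1$, the point $T^n_\omega x$ is $U_n$ plus a quantity independent of $U_n$. Since $\mathbb P\ll\nu\otimes\mathrm{Leb}$, the system is aperiodic. Finally,
$$\int\varphi(h)\,d(\nu\otimes\mu)\le\varphi(1)+\mathbb E\,\psi(n_0)\le\varphi(1)+\mathbb E\,[(2J+1)\psi(J)]<\infty .$$

*Failure of the law.* Fix $x$, and consider the events
$$E_j=\{n_j\ge\log(8j),\ \operatorname{dist}(U_j,x)<1/(8j)\}.$$
Given the sequence $(n_j)$, they are independent, with probabilities $\mathbf 1_{\{n_j\ge\log(8j)\}}/(4j)$.

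Let $J_i$ be the height of the $i$-th complete block after time $0$, and put $c=2\mathbb EJ+2$. By the law of large numbers, this block ends before time $ci$ for all large $i$. It then contributes at least
$$W_i=\frac{(J_i-\log(8ci))^+}{4ci}$$
to the sum of those probabilities.

The $W_i$ are independent. Moreover, $\min(1,W_i)\ge J_i/(8ci)$ when $J_i\le i\le e^{J_i/2}/(8c)$. For large $J$, the sum of $J/(8ci)$ over $J\le i\le e^{J/2}/(8c)$ is at least a constant times $J^2$. Hence $\sum_i\mathbb E\min(1,W_i)=\infty$, and so $\sum_iW_i=\infty$ almost surely. By the second Borel–Cantelli lemma, $E_j$ occurs infinitely often almost surely.

On $E_j$, the ball $B=B(x,1/(4j))$ satisfies $\mu^{\theta^j\omega}(B)\ge1/2$ and $\mu(B)=1/(2j)$. Therefore, along a sequence of radii tending to $0$,
$$\mu^\omega\Big(\tau^\omega_B>\frac{1/2}{\mu(B)}\Big)=\mu^\omega(\tau^\omega_B>j)\le\frac12<e^{-1/2}.\qquad∎$$
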